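# The random field Ising chain after a quench: Scaling limits and ageing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Glauber dynamics of the one-dimensional Ising model in a random field, started from independent spins, at large times and strong coupling. We prove that the configuration at time $t$ is essentially an explicit function of the field, as predicted by Fisher, Le Doussal and Monthus. We obtain scaling limits in three regimes of a vanishing uniform field, and we prove their logarithmic ageing law and their persistence exponent for a single spin.

## 1. Introduction

The random field Ising chain is one of the simplest spin systems with frozen disorder. Each integer carries a spin $\pm1$, neighbouring spins prefer to agree with strength $J$, and each spin feels its own random field. We start from independent spins, as after a quench from infinite temperature, and run the Glauber dynamics. For large $J$ the chain is best described by its *domain walls*. Walls of one orientation perform random walks in the potential formed by the partial sums of the field. Walls of the other orientation move in the opposite potential, and two walls annihilate when they meet.

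A single wall is a Sinai walk. At time $t$ it is trapped in a valley of depth at least $\log t$, see Sinai (1982), and it *ages* on a logarithmic scale, see Dembo, Guionnet and Zeitouni (2001). Fisher, Le Doussal and Monthus (1998, 2001) treated the system of all walls by a non-rigorous renormalisation. They predicted that

- at time $t$ the spins follow the direction of the potential, once its oscillations smaller than $\min\{\log t,4J\}$ have been erased;
- before equilibrium is reached, the correlation of a spin at times $t$ and $t^r$ tends to $\frac4{3r}-\frac1{3r^2}$;
- in the same regime, the probability that a spin has not flipped by time $t$ decays like $(\log t)^{-2}$.

The closest rigorous work concerns equilibrium. Collin, Giacomin and Hu (2024) proved the first prediction for the Gibbs measure, and Giacomin and Greenblatt (2022) found the asymptotics of the free energy. Out of equilibrium, zero-temperature chains with random update rates can be studied by duality with trap models, see Fontes, Isopi and Newman (2002), but a random field destroys this duality. To our knowledge the dynamical predictions have remained open.

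In this paper we prove all three, the last up to powers of $\log\log t$. The statements of Theorems 2.2 and 2.3 (b) are modelled on those of Gantert, Mörters and Wachtel (2010) for trap models. They let the drift vanish as the system gets older, describe the walk by a scale function and a speed measure as in Stone (1963), and derive ageing from the environment around the particle after cutting the line into independent stretches. The picture is similar for domain walls, with a uniform field in the role of the drift, and we again find three regimes.

The new difficulty is annihilation. The plus spins could die out in a stretch which favours them, long before the walls feel the size of this stretch, and for $J=\infty$ they are never created afresh. We rule this out by treating the two ends of a domain as one walk on an electrical network, and by making many independent attempts to grow a domain at the record points of the potential.

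Section 2 contains the precise results. The description of the configuration is proved in Section 3, the scaling limits in Section 4, the ageing results in Sections 5 and 6, and the persistence result in Section 7.

## 2. Statement of the main results

Let $(h_x\colon x\in\mathbb Z)$ be independent and identically distributed with
$$\mathbb Eh_0=0,\qquad \vartheta^2:=4\,\mathbb Eh_0^2>0,\qquad \mathbb Ee^{c|h_0|}<\infty\ \text{ for some }c>0 .$$
Given a *uniform field* $H\in\mathbb R$, define the *potential* $V\colon\mathbb R\to\mathbb R$ by $V(0)=0$,
$$\Delta_x:=V(x)-V(x-1)=2(h_x+H)\qquad\text{for }x\in\mathbb Z,$$
and linear interpolation.

The initial spins $\sigma_x(0)$ are independent of each other and of the field, and equal $+1$ with a fixed probability $\rho\in(0,1)$. Each site has a Poisson clock of rate one. When the clock at $x$ rings, the spin is set to $+1$ with probability
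$$\frac1{1+\exp\{-2J(\sigma_{x-1}+\sigma_{x+1})-\Delta_x\}},\tag{2.1}$$
and to $-1$ otherwise. The temperature is absorbed in the parameters. We allow all $J\in(0,\infty]$, with $\infty\cdot0=0$. The measure $\mathbb P$ averages over the field, the initial spins and the dynamics. We put
$$\Gamma=\Gamma(t)=\min\{\log t,\,4J\}.$$

Let $f\colon\mathbb R\to\mathbb R$ be continuous and unbounded on both half-lines, and let $u>0$. Let $[0,\theta_u^+]$ and $[\theta_u^-,0]$ be the shortest intervals of this form on which $\max f-\min f=u$. Denote the minima of $f$ on these intervals by $m_u^+$ and $m_u^-$, and define
$$Z_u(f)=m_u^+-m_u^-,\qquad Z_u(f,x)=Z_u\big(f(x+\cdot)\big).$$
If $Z_u(f)>0$, then $f$ climbs by $u+Z_u(f)$ from the lowest point of the left interval to the highest point of the right one, and never falls by more than $u$ on the way. Thus $\operatorname{sign}Z_u(f,x)$ is the direction of $f$ at $x$ after oscillations of size at most $u$ have been erased. This is the configuration predicted by Fisher, Le Doussal and Monthus. A closely related description of it is used by Collin, Giacomin and Hu (2024).

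**Theorem 2.1 (The configuration at time $t$).** *For every $K\ge0$ there is a constant $C$, depending only on $K$, $\rho$ and the law of $h_0$, such that*
$$\mathbb P\big\{\sigma_x(t)\ne\operatorname{sign}Z_\Gamma(V,x)\big\}\le C\,\frac{(\log\Gamma)^C}{\Gamma}$$
*for all $x\in\mathbb Z$ and all $t,J,H$ with $\Gamma\ge3$ and $|H|\le K/\Gamma$.*

Let $W^\mu$ be a two-sided Brownian motion with drift $\mu$, and put $\Sigma^\mu(y)=\operatorname{sign}Z_1(W^\mu,y)$. Define the rescaled spin field by
$$\Sigma^{(t)}(y)=\sigma_{\lfloor y\Gamma^2/\vartheta^2\rfloor}(t).$$
We write $\Longrightarrow$ for convergence in distribution in $L^1_{\rm loc}(\mathbb R)$.

**Theorem 2.2 (Scaling limits).** *Let $t$ and $J$ vary so that $\Gamma\to\infty$, and let $H=\mu\vartheta^2/(2\Gamma^\beta)$ with $\mu,\beta\ge0$.*

*(a) If $\beta<1$ and $\mu>0$, then $\Sigma^{(t)}\Longrightarrow1$.*

*(b) If $\beta=1$ and $\mu>0$, then $\Sigma^{(t)}\Longrightarrow\Sigma^\mu$ and*
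$$\mathbb E\sigma_0(t)\longrightarrow\coth\mu-\frac{\mu}{\sinh^2\mu}.$$

*(c) If $\beta>1$ or $\mu=0$, then $\Sigma^{(t)}\Longrightarrow\Sigma^0$.*

The magnetisation in (b) was also predicted by Fisher, Le Doussal and Monthus (2001). The underlying decomposition of Brownian motion into slopes is due to Neveu and Pitman (1989), and the sign changes at the origin as the scale grows were analysed by Cheliotis (2005). We compute directly what we need about these limits.

In the next two theorems $J$ may depend on $t$.

**Theorem 2.3 (Ageing).** *Let $H=0$.*

*(a) If $\Gamma(t)\to\infty$ and $\Gamma(t')/\Gamma(t)\to r\in[1,\infty)$, then*
$$\mathbb E\big[\sigma_0(t)\sigma_0(t')\big]\longrightarrow\frac4{3r}-\frac1{3r^2}.$$

*(b) If $r>1$ and $\liminf_{t\to\infty}4J/\log t>r$, then*
$$\lim_{t\to\infty}\mathbb P\big\{\sigma_0(s)=\sigma_0(t)\text{ for all }t\le s\le t^r\big\}=\frac5{12\,r^2}.$$

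**Theorem 2.4 (Persistence).** *Let $H=0$ and $\liminf_{t\to\infty}4J/\log t>1$. There is a constant $C$ such that, for all large $t$,*
$$\frac{(\log\log t)^{-C}}{(\log t)^2}\le\mathbb P\big\{\sigma_0(s)=\sigma_0(0)\text{ for all }s\le t\big\}\le\frac{(\log\log t)^{C}}{(\log t)^2}.$$

**Remark 2.5.** None of the limits depends on $\rho$. Theorem 2.3 (a) also describes the end of ageing: once $t\ge e^{4J}$ we have $r=1$ for every later $t'$. The limit in (b) does not tend to one as $r\downarrow1$, because walls make brief excursions from their traps which are not seen at fixed times.

**Remark 2.6.** Theorems 2.3 and 2.4 also hold for the *spin glass chain* with couplings $\pm J$ of independent fair signs, a constant field $h\neq0$, and $\rho=\frac12$. Choose signs $\eta_x$, with $\eta_0$ fair, such that $\eta_x\eta_{x+1}$ is the sign of the coupling between $x$ and $x+1$. Then $(\eta_x\sigma_x(t))$ is our model with $h_x=h\eta_x$.

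## 3. Proof of Theorem 2.1

We follow a single interval of plus spins. If its right end lies well above the potential on its left, then its left end runs down the slope before the two ends meet. The interval then lives for a time exponential in the height gained. We use this twice. First we grow an interval of height $\log^2\Gamma$ from the initial configuration, with a probability that is only polynomially small in $\log\Gamma$. A slope offers enough independent attempts for one to succeed, and we then grow that interval to height $\Gamma$.

Attach an independent uniform variable to every ring, and set the spin to $+1$ if this variable is at most (2.1). This coupling is monotone in the configuration and in $H$. Replacing $(\sigma,V)$ by $(-\sigma,-V)$ preserves our assumptions, so every statement about plus spins has a counterpart for minus spins.

For an interval $I=[x_0,x_1]$ with integer endpoints define the largest step, rise and fall by
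$$\omega(I)=\max_{x_0<x\le x_1}|\Delta_x|,\qquad R(I)=\max_{x\le y\text{ in }I}\big(V(y)-V(x)\big),\qquad D(I)=\max_{x\le y\text{ in }I}\big(V(x)-V(y)\big).$$
Let $\xi^I$ be the dynamics with $J=\infty$ on the sites of $(x_0,x_1]$, with the same clocks and initial spins as $\sigma$, and with all other spins frozen at $-1$. It is increasing in $I$.

Call a ring a *defect* if it could set the spin against two agreeing neighbours. Defects at $x$ occur at rate at most $2e^{|\Delta_x|-4J}$, and
$$\sigma(s)\ge\xi^I(s)\quad\text{until the first defect in }I.\tag{3.1}$$

Put $p_x=1/(1+e^{-\Delta_x})$. The *right wall* in $I$ jumps from $x-1$ to $x$ at rate $p_x$, and back at rate $1-p_x$. It has speed measure $e^{V(x)}$ and scale function $S$ given by
$$S(x)-S(x-1)=e^{-V(x-1)}+e^{-V(x)}.$$
This means that it jumps from $x$ to a neighbour $y$ at rate $e^{-V(x)}/|S(y)-S(x)|$. The *left wall* is defined in the same way with $-V$ in place of $V$. A *pair of walls* $(a_s,b_s)$ consists of a left wall and a right wall which move independently, given the field. We write $\mathsf P$ and $\mathsf E$ for its law and expectation.

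Start the dynamics with $J=\infty$ in $I$ with plus spins exactly on $(a,b]$, where $b-a\ge2$. By (2.1) the plus spins occupy $(a_s,b_s]$, for a pair of walls, up to the time
$$\zeta=\inf\{s\colon b_s-a_s=1\}.$$
After $\zeta$ we continue the pair using auxiliary randomness.

**Lemma 3.1.** *Let $I$ have length $L$ and put $\omega=\omega(I)$. Start a pair of walls in $I$ at $(a,b)$, with $b-a\ge2$. For an integer $A\le a$ in $I$, let $T$ be the hitting time of $(A,b)$ and let $\gamma=V(b)-\max_{[A,a]}V$.*

*(a) $\mathsf P\{\zeta<T\}\le2Le^{(\omega-\gamma)/2}$ and $\mathsf E[\zeta\wedge T]\le2L^3e^{R(I)-\gamma}$.*

*(b) $\mathsf P\{T<\zeta\le t\}\le2Lt\,e^{\omega-V(b)+V(A)}$.*

*(c) If $t\ge2L^3(1+\omega)e^{D(I)}$ then, from any starting point, the law of either wall at time $t$ is at most twice its normalised speed measure.*

*(d) From any starting point, the right wall reaches the right end of $I$ in expected time at most $2L^2e^{D(I)}$. The same holds for the left wall and the left end.*

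*Proof.* The pair is reversible for the weights $e^{V(y)-V(x)}$. Consider the electrical network on $\{(x,y)\colon x<y\}$ in which conductance equals weight times jump rate; see Chapter 2 of Lyons and Peres (2016) for the standard facts used here.

The set $\mathcal K=\{y-x=1\}$ has $L$ points, each of weight at most $e^\omega$. So the edges leaving it have total conductance at most $2Le^\omega$. The path $(a,b),(a-1,b),\dots,(A,b)$ has resistance
$$\sum_{x=A+1}^a e^{-V(b)}\big(e^{V(x-1)}+e^{V(x)}\big)\le2Le^{-\gamma}.$$

As a function of the starting point, $\varphi=\mathsf P\{\zeta<T\}$ minimises the energy among functions equal to one on $\mathcal K$ and to zero at $(A,b)$. Its energy is therefore at most that of $\mathbf 1_{\mathcal K}$. The Cauchy–Schwarz inequality along the path gives $\varphi(a,b)^2\le2Le^\omega\cdot2Le^{-\gamma}$. Moreover, the expected time spent in any state before $\zeta\wedge T$ is at most its weight times the resistance of the path. The total weight is at most $L^2e^{R(I)}$, and (a) follows.

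By reversibility, the pair started at $(A,b)$ is at $(x,y)$ at any given time with probability at most $e^{V(y)-V(x)}/e^{V(b)-V(A)}$. The expected number of its jumps from $\{y-x=2\}$ to $\mathcal K$ up to time $t$ is therefore at most $t\cdot2Le^\omega/e^{V(b)-V(A)}$. This proves (b).

For (c) and (d) it suffices to consider the right wall. Its expected passage time from $x-1$ to $x$ is
$$\big(S(x)-S(x-1)\big)\sum_{y\in I,\,y<x}e^{V(y)}\le2Le^{D(I)},\tag{3.2}$$
which gives (d). If $\pi$ is the normalised speed measure, then for every function $g$,
$$\operatorname{Var}_\pi g=\sum_{y<z}\pi(y)\pi(z)\big(g(z)-g(y)\big)^2\le L\sum_x\big(g(x)-g(x-1)\big)^2\sum_{y<x}\pi(y).$$
By (3.2) the spectral gap $\lambda$ is at least $(2L^2e^{D(I)})^{-1}$. The density at time $t$ with respect to $\pi$ is at most $1+e^{-\lambda t}/\min\pi$, and $\min\pi\ge e^{-L(1+\omega)}$. This proves (c). ∎

From now on $\Gamma$ is large and $|H|\le K/\Gamma$. Put
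$$v=\log^2\Gamma,\qquad t_0=e^{3v},\qquad\Lambda=\big[-\lfloor\Gamma^3\rfloor,\lfloor\Gamma^3\rfloor\big].$$
We call an event *negligible* if its probability is $O(\Gamma^{-3})$. For each fixed $r$, outside a negligible event,
$$\omega(\Lambda)\le v/2\qquad\text{and}\qquad|\theta^\pm_{r\Gamma}(V)|\le\Gamma^3/2.\tag{3.3}$$
The first claim follows from the exponential moment. For the second, note that $V$ changes by more than $r\Gamma$ over a block of length $\lceil\Gamma^2\rceil$ with probability bounded away from zero.

Let $\tau\le\infty$ be the first positive integer with $V(\tau)\ge2v$. Call the origin *fertile* if there is an integer $0<b<\tau$ with $V(b)\ge v$ such that, at some time $s\le t_0$, we have $\xi^{[0,b]}(s)=+1$ on all of $(0,b]$. Fertility of other points is defined by translation.

**Lemma 3.2.** *There is a constant $C_1$ such that the origin is fertile with probability at least $v^{-C_1}$.*

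*Proof.* Let $a$ be the first positive integer with $V(a)\ge v$. By Donsker's theorem and the exponential moment, there is $C_2$ such that the event
$$a\le v^2,\qquad V>-v\text{ on }[0,a],\qquad\omega([0,a])\le C_2\log v$$
has probability bounded away from zero.

Fix $\delta>0$ with $\mathbb P\{\delta\le\Delta_1\le1/\delta\}\ge\delta$ for all small $H$. Let $k=\lceil C_3\log v\rceil$ and $b=a+k$. With conditional probability at least $(\rho\delta)^k$, every site of $(a,b]$ has initial spin $+1$ and increment in $[\delta,1/\delta]$.

On these events $V\le v+O(\log v)$ on $[0,b]$, so $b<\tau$. Apply Lemma 3.1 (a) with $I=[0,b]$ and $A=0$. We have $L\le2v^2$, $\gamma\ge\delta k$ and $R(I)\le2v+O(\log v)$. If $C_3$ is large, then $\mathsf P\{\zeta<T\}\le\frac14$ and $\mathsf E[\zeta\wedge T]\le t_0/4$. Hence, with probability at least $\frac12$, the interval grows to $(0,b]$ by time $t_0$. By monotonicity the origin is then fertile. ∎

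Choose $C_1$ to work for both signs of the spins, and put
$$n=\lceil v^{C_1+1}\rceil,\qquad w=3nv .$$
Then $w$ is bounded by a power of $\log\Gamma$. The next lemma shows that a rise of the potential carries an interval of plus spins for almost as long as its height allows.

**Lemma 3.3.** *Suppose that, on an event determined by the field, an interval $I\subset\Lambda$ and integers $A<B$ in $I$ are chosen as functions of the field, with $V(B)-V(A)\ge w$. On this event one can construct a pair of walls $(a_s,b_s\colon s\ge t_0)$ in $I$, with random starting points, such that outside a negligible event*
$$b_s-a_s\ge2\quad\text{and}\quad\xi^I(s)=+1\text{ on }(a_s,b_s],\qquad\text{for all }t_0\le s\le e^{V(B)-V(A)-2w}.$$

*Proof.* For an integer $x$, put $\tau_0=x$ and let $\tau_{i+1}$ be the first integer after $\tau_i$ at which $V\ge V(\tau_i)+2v$. The fields, initial spins and clocks at different sites are independent and identically distributed, and fertility of $\tau_i$ depends only on the sites in $(\tau_i,\tau_{i+1}]$. The strong Markov property and Lemma 3.2 give
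$$\mathbb P\{\tau_n<\infty\text{ and none of }\tau_0,\dots,\tau_{n-1}\text{ is fertile}\}\le(1-v^{-C_1})^n\le e^{-v}.$$
Outside a negligible event this happens for no $x\in\Lambda$, and (3.3) holds.

Now let $x$ be the first integer in $[A,B]$ with $V(x)\ge V(B)-w$. Each overshoot is at most $v/2$, and $v/2+n(2v+v/2)\le w$, so $\tau_n\le B$. Each $\tau_i$ maximises $V$ on $[A,\tau_i]$. Taking for $a$ a fertile $\tau_i$ with $i<n$, we find $A\le a<b\le B$ with
$$V(b)\ge V(B)-w,\qquad V(b)-\max_{[A,a]}V\ge v,\tag{3.4}$$
such that $\xi^I=+1$ on $(a,b]$ at some time not exceeding $t_0$. By (3.3) we have $b-a\ge2$.

Given the field, the first time at which $\xi^I=+1$ on some interval satisfying (3.4) is a stopping time. At this time start the dynamics in $I$ from one such interval alone, using the same clocks. It stays below $\xi^I$ and defines the pair of walls. If the stopping time exceeds $t_0$, start a pair arbitrarily at time $t_0$.

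By Lemma 3.1 (a) and (b), the conditional probability that the walls come within distance one during the next $e^{V(B)-V(A)-2w}$ time units is at most
$$4\Gamma^3e^{-v/4}+4\Gamma^3e^{v/2-w}=O(\Gamma^{-3}).\qquad∎$$

We also need to know that $Z_\Gamma$ is rarely close to zero.

**Lemma 3.4.** *Let $\log\Gamma\le\delta\le\Gamma/4$.*

*(a) The walk $(V(x)\colon x=0,1,\dots)$ reaches $[\Gamma/2,\infty)$ before $(-\infty,-\delta)$ with probability at most $C\delta/\Gamma$. The same holds for $-V$.*

*(b) $\mathbb P\{|Z_\Gamma(V)|\le\delta/2\}\le C\delta/\Gamma$.*

*Proof.* (a) Let $q$ be this probability, $N$ the exit time and $\omega=\omega([0,N])$. The block argument used for (3.3) gives $\mathbb EN\le C\Gamma^2$. By Wald's identity, $\mathbb Ee^{c\omega}\le C\Gamma^2$ for some $c>0$.

If $\lambda=K'/\Gamma$ with $K'$ large, then $\mathbb Ee^{-\lambda\Delta_1}\ge1$, so $e^{-\lambda V}$ is a submartingale. Optional stopping and Jensen's inequality yield
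$$q\,(1-e^{-K'/2})\le\mathbb Ee^{\lambda(\delta+\omega)}-1\le e^{\lambda\delta}(C\Gamma^2)^{\lambda/c}-1\le C\delta/\Gamma .$$

(b) As $m_\Gamma^+$ and $m_\Gamma^-$ are independent, it suffices to bound $\mathbb P\{m\le m_\Gamma^+\le m+\delta\}$ uniformly in $m$. On this event $V$ visits both $(-\infty,m+\delta]$ and $[m+\Gamma,\infty)$ before leaving $[m,m+\Gamma+\delta]$. From the first integer at which it lies in one of these two sets, it therefore moves by $\Gamma-\delta$ in one direction before moving by more than $\delta$ in the other. Now use (a) and the strong Markov property. ∎

We now prove Theorem 2.1, where we may take $x=0$. By Lemma 3.4, $\mathbb P\{|Z_\Gamma(V)|\le10w\}\le Cw/\Gamma$. By symmetry it remains to show that the event $\{Z_\Gamma(V)>10w,\ \sigma_0(t)=-1\}$ is negligible. Put
$$u=\Gamma-2w,\qquad t_1=\min\{t,e^{4J-w}\}\in[e^{\Gamma-w},e^\Gamma].$$

As functions of $u$, the minima $m_u^\pm$ decrease and the maxima $m_u^\pm+u$ increase. Hence $Z_u$ is Lipschitz in $u$ with constant one, and $Z_\Gamma>10w$ implies $Z_u>8w$.

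Take a minimiser of $V$ on $[\theta_u^-,0]$ and a maximiser on $[0,\theta_u^+]$. Round them towards zero to obtain integers $A$ and $B$, and let $I=[A,B]$. On the event (3.3) we have
$$V(B)-V(A)\ge u+Z_u-v\ge\Gamma+5w,\qquad D(I)\le u .$$
For the second bound, a fall on one side of the origin is at most $u$, and a fall across the origin is at most $u-Z_u$.

Apply Lemma 3.3 and write $(a,b)=(a_{t_1},b_{t_1})$. Since $t_1-t_0\ge\frac12e^{u+w}$, Lemma 3.1 (c) applies. It shows that each of the events $\{V(b)<V(B)-w\}$ and $\{V(a)>V(A)+w\}$ has conditional probability at most $C\Gamma^3e^{-w}$. A defect in $\Lambda$ before time $t_1$ has probability at most $C\Gamma^3e^{v/2-w}$. Using (3.1), outside a negligible event,
$$\sigma(t_1)=+1\text{ on }(a,b],\qquad V(a)\le m_u^-+2w,\qquad V(b)\ge m_u^++u-2w.\tag{3.5}$$
As $Z_u>8w$, it follows that, for $A\le x\le0\le y\le B$,
$$V(b)-V(x)\ge6w,\qquad V(y)-V(a)\ge6w,\qquad V(b)-V(a)\ge\Gamma+2w.\tag{3.6}$$
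In particular $a<0<b$. This completes the proof if $t=t_1$.

If $t>t_1$, then $4J-w<\Gamma\le4J$. From time $t_1$ on, $\sigma$ dominates the dynamics with coupling $J$ on $(a,b]$, with minus spins outside, started from all plus. This dynamics in turn dominates its stationary law, the Gibbs measure with weights
$$\exp\Big\{J\sum\sigma_x\sigma_{x+1}+\tfrac12\sum\Delta_x\sigma_x\Big\}.$$

We bound the Gibbs probability of $\sigma_0=-1$ by a Peierls argument. Let $(x,y]$ be the maximal interval of minus spins in $(a,b]$ which contains $0$. Flipping it multiplies the weight by $e^{V(y)-V(x)}$ and by a further factor. This factor is $e^{4J}$, $1$ or $e^{-4J}$, according as none, one or both of the equalities $x=a$, $y=b$ hold. By (3.6) and $D(I)\le\Gamma-2w$, the product is at least $e^w$ in every case. For fixed $x,y$ the flip is injective, so the probability is at most $C\Gamma^6e^{-w}$. This completes the proof of Theorem 2.1.

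## 4. Proof of Theorem 2.2

By Theorem 2.1 we only have to pass to the limit in the potential. Put
$$f_t(y)=\Gamma^{-1}V(y\Gamma^2/\vartheta^2).$$
By Donsker's theorem, $f_t$ converges in law, locally uniformly, to $W^\mu$ in case (b) and to $W^0$ in case (c). We treat (c) as the case $\mu=0$ of (b).

The functional $Z_u$ is continuous. Indeed, suppose two functions differ by at most $\varepsilon$ on a sufficiently large interval. When the first of them reaches oscillation $u$, the other has oscillation at least $u-2\varepsilon$. Hence their values of $m_u^\pm$ differ by at most $3\varepsilon$.

Let $Y_u=m_u^+(W^\mu)+u/2$ be the midpoint of the range on the right. Let $\widetilde Y_u$ be the same quantity for $y\mapsto-W^\mu(-y)$. These two processes are independent with the same law, and
$$Z_u(W^\mu)=Y_u+\widetilde Y_u.\tag{4.1}$$
For $|y|<\frac12$ we have $Y_1<y$, up to a null event, exactly when $W^\mu$ hits $y-\frac12$ before $y+\frac12$. Using the scale function $1-e^{-2\mu x}$, we find that $Y_1$ has density $\mu e^{2\mu y}/\sinh\mu$ on $[-\frac12,\frac12]$, read as $1$ if $\mu=0$. Therefore $Z_1(W^\mu)$ has density
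$$\frac{\mu^2}{\sinh^2\mu}\,(1-|z|)\,e^{2\mu z}\qquad\text{on }[-1,1].\tag{4.2}$$

In particular, almost surely $Z_1(W^\mu,y)\ne0$ for almost every $y$. By Skorokhod's representation and bounded convergence, the function $y\mapsto\operatorname{sign}Z_\Gamma(V,\lfloor y\Gamma^2/\vartheta^2\rfloor)$ converges in law to $\Sigma^\mu$. By Theorem 2.1 its expected $L^1$-distance from $\Sigma^{(t)}$ on any bounded interval tends to zero. Integrating $\operatorname{sign}z$ against (4.2) gives
$$\frac{\sinh2\mu-2\mu}{2\sinh^2\mu}=\coth\mu-\frac\mu{\sinh^2\mu}.$$
This proves (b) and (c).

In case (a), monotonicity in $H$ and part (b) give $\liminf\mathbb E\sigma_0(t)\ge\coth\nu-\nu/\sinh^2\nu$ for every $\nu>0$. Letting $\nu\to\infty$ shows that $\mathbb E\sigma_0(t)\to1$, and (a) follows by translation invariance.

## 5. Proof of Theorem 2.3 (a)

Write $W=W^0$. Apply Theorem 2.1 at both times, and recall that $Z_u$ is continuous in the path and Lipschitz in $u$. The correlation then converges to
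$$\mathbb E\big[\operatorname{sign}Z_1(W)\operatorname{sign}Z_r(W)\big]=1-4\,\mathbb P\{Z_1(W)>0>Z_r(W)\}.$$
We compute this using (4.1).

Let $\epsilon=+1$ if $W(\theta_1^+)$ is the maximum of $W$ on $[0,\theta_1^+]$, and $\epsilon=-1$ otherwise. Define $\tilde\epsilon$ in the same way for $y\mapsto-W(-y)$. To have $\epsilon=+1$ and $-m_1^+\in[z,z+dz]$, the path must, to first order in $dz$, hit $-z$ before $1-z$ and then rise by one before losing $dz$. This has probability $(1-z)\,dz$. Hence $Y_1$ is uniform on $[-\frac12,\frac12]$ and
$$\mathbb P\{\epsilon=\pm1\mid Y_1\}=\tfrac12\pm Y_1 .$$
Let $N$ be the number of negative signs among $\epsilon,\tilde\epsilon$. For $0<z<1$ we obtain
$$\begin{gathered}\mathbb P\{Z_1\in dz\}=(1-z)\,dz,\qquad\mathbb E[N;Z_1\in dz]=(1-z)^2\,dz,\\ \mathbb P\{N=2,\,Z_1\in dz\}=\tfrac16(1-z)^3\,dz.\end{gathered}\tag{5.1}$$

Put $k=r-1$ and condition on the path up to $\theta_1^+$. If $\epsilon=+1$, the gambler's ruin formula shows that $m_1^+-m_r^+>y$ with probability $(k-y)/r$, for $0\le y\le k$. Thus $Y_r-Y_1$ has an atom of mass $1/r$ at $\epsilon k/2$, and density $1/r$ on $[-k/2,k/2]$. By symmetry the same holds if $\epsilon=-1$.

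Consequently, given $N$ and $Z_1=z>0$, the probability of $Z_r<0$ vanishes if $z\ge k$. For $z<k$ it equals
$$r^{-2}\Big(\tfrac12(k-z)^2+N(k-z)+\mathbf 1\{N=2\}\Big).$$
By (5.1),
$$r^2\,\mathbb P\{Z_1>0>Z_r\}=\int_0^{k\wedge1}\Big(\tfrac12(k-z)^2(1-z)+(k-z)(1-z)^2+\tfrac16(1-z)^3\Big)\,dz.$$
The integrand is minus the derivative of $\frac14(k-z)^2(1-z)^2+\frac16(k-z)(1-z)^3$, so the integral equals $k^2/4+k/6$. The limit is therefore
$$1-\frac{k^2+2k/3}{r^2}=\frac4{3r}-\frac1{3r^2},$$
as claimed.

## 6. Proof of Theorem 2.3 (b)

Here we have to control all times in an interval. The first lemma keeps a wall away from the origin, and the second forces it to make a visit.

**Lemma 6.1.** *Let $x<b\le B$ be integers in $I$. A right wall started at $b$ avoids $x$ up to time $t$ with probability at least*
$$\frac{S(b)-S(x)}{S(B)-S(x)}\,\big(1-te^{V(x)-V(B)}\big).$$

*Proof.* The fraction is the probability of reaching $B$ before $x$. By reversibility, the expected number of jumps from $x+1$ to $x$ up to time $t$, starting from $B$, is at most
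$$\frac{te^{-V(B)}}{S(x+1)-S(x)}\le te^{V(x)-V(B)}.\qquad∎$$

**Lemma 6.2.** *Suppose that, on an event determined by the field, an interval $I\subset\Lambda$ is chosen as a function of the field, with left end $-1$ or right end $0$, and with $D(I)\ge R(I)+5w$. Let $s=e^{D(I)-3w}$. Outside a negligible event, either there is a defect in $I$ before time $2s$, or $\sigma_0=-1$ at some time in $[s,2s]$.*

*Proof.* We prove the counterpart for plus spins, in which $R$ and $D$ are exchanged. Apply Lemma 3.3 with $A,B$ realising $R(I)$. Its conclusion holds throughout $[s,2s]$, because $t_0\le s$ and $2s\le e^{R(I)-2w}$.

If the left end of $I$ is $-1$, then by Lemma 3.1 (d) and Markov's inequality the left wall visits $-1$ during $[s,2s]$, except with probability $C\Gamma^6e^{-2w}$. At that moment site $0$ belongs to the interval of plus spins. If the right end of $I$ is $0$, use the right wall instead. The claim follows from (3.1). ∎

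Under the assumption of (b) we have $\Gamma=\log t$ and $t_1=t$ for large $t$, and a defect in $\Lambda$ before time $t^r$ is negligible. Let $\mathcal P$ be the set of paths $f$ with
$$Z_1>0,\qquad f>m_1^+\text{ on }[\theta_1^+,\theta_r^+],\qquad f<m_1^-+1\text{ on }[\theta_r^-,\theta_1^-].$$
For $W$ this requires $Z_1>0$ and $\epsilon=\tilde\epsilon=+1$, followed on each side by an event of conditional probability $1/r$. By (5.1) and symmetry, $\mathbb P\{\epsilon=\tilde\epsilon=+1,\,Z_1<0\}=\frac1{24}$. Hence
$$\mathbb P\{W\in\mathcal P\}=\Big(\frac14-\frac1{24}\Big)\frac1{r^2}=\frac5{24r^2}.$$
It suffices to show that this is the limit of
$$q(t)=\mathbb P\{\sigma_0(s)=+1\text{ for all }t\le s\le t^r\}.$$
We use that, for fixed $u$, the maps $(f,u')\mapsto\theta^\pm_{u'}(f)$ are almost surely continuous at $(W,u)$. This holds because $W$ immediately enlarges its range beyond $\theta^\pm_u$.

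For the lower bound, let $\mathcal P_\delta$ be the set of paths with
$$Z_1>\delta,\qquad f>m_1^++\delta\text{ on }[\theta_{1-\delta}^+,\theta_{r+\delta}^+],\qquad f<m_1^-+1-\delta\text{ on }[\theta_{r+\delta}^-,\theta_{1-\delta}^-].$$
Suppose that $f_t\in\mathcal P_\delta$, and that (3.3) and (3.5) hold. At time $t$ start the dynamics with $J=\infty$ in $\Lambda$ from the interval $(a,b]$ of (3.5). It stays below $\sigma$ in the absence of defects.

The minimum $m_\Gamma^+(V)$ is attained at an integer $0\le x<\theta^+_{(1-\delta)\Gamma}$. By (3.5) we have $V(b)\ge V(x)+\Gamma-4w$, and so $b>\theta^+_{(1-\delta)\Gamma}$. With $B=\lfloor\theta^+_{(r+\delta)\Gamma}\rfloor$ we get
$$\frac{S(B)-S(b)}{S(B)-S(x)}\le2\Gamma^3e^{-\delta\Gamma},\qquad t^re^{V(x)-V(B)}\le e^{v-\delta\Gamma}.$$
By Lemma 6.1 the right wall stays positive up to time $t^r$, with probability tending to one. In the same way the left wall stays negative, and then $\sigma_0$ remains $+1$. Hence $\liminf q(t)\ge\mathbb P\{W\in\mathcal P_\delta\}$. Almost every path in $\mathcal P$ belongs to $\mathcal P_\delta$ for all small $\delta$, so letting $\delta\downarrow0$ gives the lower bound.

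For the upper bound, fix $u\in(1,r)$ and $\delta>0$. Let $\mathcal Q_{u,\delta}$ be the set of paths whose largest fall exceeds their largest rise by more than $\delta$ on at least one of the intervals $[0,\theta_u^+]$ and $[\theta_u^-,0]$.

If $f_t\in\mathcal Q_{u,\delta}$, then Lemma 6.2 applies to $[-1,\lfloor\theta^+_{u\Gamma}\rfloor]$ or to $[\lceil\theta^-_{u\Gamma}\rceil,0]$, with $D(I)=u\Gamma+O(v)$. Outside a negligible event, $\sigma_0=-1$ at some time in $[t,t^r]$. Together with Theorem 2.1 this gives, for every finite set $U\subset(1,r)$,
$$\limsup_{t\to\infty}q(t)\le\mathbb P\big\{Z_1(W)\ge0,\ W\notin\mathcal Q_{u,\delta}\text{ for all }u\in U\big\}.$$

Suppose that $W$ visits the level $m_1^+$ during $[\theta_1^+,\theta_r^+]$. Almost surely it goes below this level immediately after the first such visit. So $W(\theta_u^+)=m_u^+$ for all $u$ in some open subinterval of $(1,r)$. For such $u$, the largest fall on $[0,\theta_u^+]$ is $u$ and the largest rise is strictly smaller. The same argument applies on the left. Thus, as $\delta\downarrow0$ and $U$ increases to the rationals in $(1,r)$, the last probability decreases to at most $\mathbb P\{W\in\mathcal P\}$. This completes the proof.

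## 7. Proof of Theorem 2.4

A plus spin persists essentially when the potential rises to height of order $\Gamma=\log t$ on its right, and falls by as much on its left, without first going far in the wrong direction. Each side costs a factor of order $1/\Gamma$. Defects in $\Lambda$ before time $t$ are negligible, and negligible events are of smaller order than both claimed bounds.

For the lower bound, let $B$ be the first positive integer with $V(B)\notin[0,2\Gamma)$. The gambler's ruin estimate for centred walks of finite variance, Theorem 5.1.7 in Lawler and Limic (2010), gives $\mathbb P\{V(B)\ge2\Gamma\}\ge c/\Gamma$.

From any point of $[0,v]$ the walk becomes negative within $v^2$ steps with probability bounded away from zero. So, outside a negligible event, it visits $[0,v]$ at most $v^3$ times before $B$. Using (3.3), with probability at least $c/(2\Gamma)$ we have
$$B\in\Lambda,\qquad V(B)\ge2\Gamma,\qquad S(B)-S(0)\le2\sum_{x=0}^Be^{-V(x)}\le3v^3 .$$
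Since $S(1)-S(0)\ge1$, Lemma 6.1 shows that in such a field a right wall started at $1$ avoids $0$ up to time $t$ with probability at least $1/(4v^3)$.

The same holds independently for a left wall started at $-1$. With probability $\rho^2$ the initial spins on $(-1,1]$ are $+1$. If neither wall visits $0$ and there is no defect, then $\sigma_0$ does not flip. The persistence probability is therefore at least $c\,v^{-6}\Gamma^{-2}-O(\Gamma^{-3})$.

For the upper bound it suffices to consider the event that $\sigma_0=+1$ throughout $[0,t]$. Put $y_0=0$ and let $y_{i+1}$ be the first integer after $y_i$ at which $V\le V(y_i)-5w$. The events
$$\{V\le V(y_i)+5w\text{ on }[y_i,y_{i+1}]\}$$
are independent, and their common probability tends to $\frac12$. Outside a negligible event one of them occurs with $2\le i\le v$. Fix the first such $i$ and let $I=[-1,y_{i+1}]$.

Put $w'=6(v+1)w$. Suppose that (3.3) holds and that, on the right of the origin, $V$ goes below $-w'$ before reaching $\Gamma/2$. This happens after $y_{i+1}$, so $I\subset\Lambda$ and $M=\max_IV$ lies in $[0,\Gamma/2]$.

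A rise in $I$ which starts at or before $y_i$ is at most $M-V(y_i)$. A rise which starts after $y_i$ is at most $10w$, and $10w\le M-V(y_i)$ because $i\ge2$. Hence
$$R(I)+5w\le M-V(y_{i+1})=D(I)\le\Gamma/2+w'.$$
By Lemma 6.2, outside a negligible event, $\sigma_0=-1$ at some time before $t$.

The same argument applies to the independent walk $y\mapsto-V(-y)$, using intervals with right end $0$. So, up to a negligible event, persistence of the plus spin forces both walks to reach $\Gamma/2$ before going below $-w'$. By Lemma 3.4 (a) this has probability at most $C(w'/\Gamma)^2$. As $v$ and $w'$ are bounded by powers of $\log\Gamma=\log\log t$, the proof is complete.
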